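\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\ol}{\overline}
\newcommand{\sd}{\partial^{-}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Optimal regularity of the singular set]{Optimal regularity of the singular set in optimal transportation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the optimal regularity of the singular set of the optimal transport map when the target is a union of two convex domains. For H\"older continuous densities, the singular set is a $C^{1,1}$ hypersurface. The two domains need not be smooth, strictly convex or disjoint, and the source is arbitrary. An example shows that $C^{1,1}$ cannot be replaced by $C^2$. If the two domains are $C^{1,\alpha}$, the singular set is $C^{2,\alpha}$, and it is smooth or analytic when the data are. These results extend to any number of separated convex targets, outside a junction set of codimension two.
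\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega,\Omega^*\subset\R^n$, $n\ge2$, be bounded open sets carrying probability densities $f$ and $g$. We assume that $\lambda^{-1}\le f\le\lambda$ in $\Omega$ and $\lambda^{-1}\le g\le\lambda$ in $\Omega^*$. By Brenier's theorem \cite{Br}, the optimal map for the quadratic cost is the gradient of a convex function $u:\R^n\to\R$ with
\begin{equation}\label{push}
(Du)_\sharp f=g .
\end{equation}
Caffarelli \cite{C92} proved that $u\in C^{1,\beta}_{\rm loc}(\Omega)$ if $\Omega^*$ is convex, and observed that this fails for a target made of two convex pieces. We study the \emph{singular set}
\[
\F:=\{x\in\Omega: u\text{ is not differentiable at }x\}
\]
when $\Omega^*$ is a finite union of convex domains $\Omega_i^*$. Fix an open ball $\B\supset\ol\Omega$ and put
\begin{equation}\label{defs}
v(y):=\max_{x\in\ol\B}\{x\cdot y-u(x)\},\qquad
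u_i(x):=\max_{y\in\ol{\Omega_i^*}}\{x\cdot y-v(y)\}.
\end{equation}
Then $u=\max_iu_i$ in $\Omega$. We write $\Omega_i:=\{x\in\Omega:u_i(x)>u_j(x)\text{ for all }j\ne i\}$.

Suppose first that there are two pieces, strictly separated by a hyperplane. Kitagawa and McCann \cite{KM} showed that $\F$ is a Lipschitz graph, and that it is $C^{1,\beta}$ under strict convexity assumptions; a similar result of Chen is discussed there. The strongest result known to us is due to Chen and Liu \cite{CL}. They proved that $\F$ is $C^{1,\beta}$ for some $\beta>0$ with no further assumption on the domains, and that it is $C^{2,\alpha}$ if the densities are $C^\alpha$ and both $\Omega_i^*$ are $C^2$ and uniformly convex. For polygonal targets in the plane, $\F$ is smooth outside a finite set \cite{CLL}. For general non-convex targets, see \cite{FK,CLLLW}.

Our first result raises the exponent $\beta$ to any number below one, for continuous densities, and dispenses with the separation.

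\begin{theorem}\label{t1}
Let $\Omega^*=\Omega_1^*\cup\Omega_2^*$ be the union of any two bounded convex domains, and let $f\in C(\Omega)$, $g\in C(\ol{\Omega^*})$. Then, for every $\eps\in(0,1)$, the set $\F$ is near each of its points a $C^{1,1-\eps}$ hypersurface separating $\Omega_1$ from $\Omega_2$, and $u_i|_{\Omega_i}$ is $C^{1,1-\eps}$ up to $\F$.
\end{theorem}

The main theorem concerns H\"older densities.

\begin{theorem}\label{t2}
In the setting of Theorem \ref{t1}, let $f\in C^\alpha_{\rm loc}(\Omega)$ and $g\in C^\alpha(\ol{\Omega^*})$ for some $\alpha\in(0,1)$.
\begin{itemize}
\item[(i)] The singular set $\F$ is locally a $C^{1,1}$ hypersurface.
\item[(ii)] Let $k\ge0$ be an integer. If $\Omega_1^*,\Omega_2^*$ are $C^{k+1,\alpha}$, $f\in C^{k,\alpha}_{\rm loc}(\Omega)$ and $g\in C^{k,\alpha}(\ol{\Omega^*})$, then $\F$ is $C^{k+2,\alpha}$ and $u_i|_{\Omega_i}$ is $C^{k+2,\alpha}$ up to $\F$.
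\item[(iii)] If $\partial\Omega_1^*,\partial\Omega_2^*$ are analytic, $f$ is analytic in $\Omega$ and $g$ is analytic on $\ol{\Omega^*}$, then $\F$ is analytic.
\end{itemize}
\end{theorem}

The case $k=0$ of (ii) gives the conclusion of \cite[Theorem 1.2]{CL} without uniform convexity, and with $C^{1,\alpha}$ in place of $C^2$. The boundary regularity assumed in (ii) is necessary on the relevant part of $\partial\Omega_i^*$, since the conclusion implies that $Du_i(\F)$ is a $C^{k+1,\alpha}$ hypersurface. Part (i) is also optimal.

\begin{theorem}\label{t3}
There is an example in $\R^2$, with constant densities, with $\Omega$ and $\Omega_2^*$ discs, and with $\Omega_1^*$ a $C^1$ strictly convex domain at positive distance from $\Omega_2^*$, in which $\F\neq\emptyset$ and no arc of $\F$ is $C^2$. Moreover, $D^2u_1$ is unbounded in $\Omega_1$ near every point of $\F$.
\end{theorem}

Products with $(0,1)^{n-2}$ give nowhere $C^2$ singular sets in every dimension. For more than two pieces we have the following structure theorem. In contrast to \cite{KM}, it needs neither strict convexity nor affine independence of the pieces. We write $\sd$ for the subdifferential.

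\begin{theorem}\label{t4}
Let $\Omega^*$ be the union of bounded convex domains $\Omega^*_1,\dots,\Omega^*_m$ with pairwise disjoint closures, and let $f\in C(\Omega)$, $g\in C(\ol{\Omega^*})$, $\eps\in(0,1)$. Put $\T:=\{x\in\Omega:\dim\sd u(x)\ge2\}$.
\begin{itemize}
\item[(i)] For $x\in\Omega$, the set $\sd u(x)$ is a polytope which meets $\ol{\Omega^*}$ exactly in its vertices, and these lie in distinct $\ol{\Omega_i^*}$.
\item[(ii)] Each $\Omega_i$ has locally Lipschitz boundary in $\Omega$, and $u_i|_{\Omega_i}$ is $C^{1,1-\eps}$ up to $\partial\Omega_i\cap\Omega$. The set $\T$ is closed in $\Omega$ and lies locally in finitely many $C^{1,1-\eps}$ submanifolds of dimension $n-2$.
\item[(iii)] Theorems \ref{t1} and \ref{t2} hold for $\F\setminus\T$, under the corresponding assumptions on the data.
\end{itemize}
\end{theorem}

All these statements are local. We claim no curvature bound at $\partial\Omega$ or at $\T$. If two pieces touch or overlap, we make no assertion at points of $\ol\F\setminus\F$.

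Formally, the curvature of $\F=\{u_1=u_2\}$ is controlled by $D^2u_1$ and $D^2u_2$. By Theorem \ref{t3} these may be unbounded, as also happens at corners in transport between convex domains \cite{CT,CFT}. The heart of Theorem \ref{t2}(i) is that their tangential parts remain bounded.

\begin{proposition}\label{ptan}
Under the hypotheses of Theorem \ref{t2}(i),
\[
0\le u_i(x_0+\tau)-u_i(x_0)-Du_i(x_0)\cdot\tau\le C|\tau|^2,\qquad i=1,2,
\]
for all small $\tau$ tangent to $\F$ at $x_0$, locally uniformly in $x_0\in\F$.
\end{proposition}

Let us describe the ideas of the proofs and where they come from.

\emph{Almost convexity.} Collins and Tong \cite{CT} discovered a monotonicity formula for transport between \emph{convex} domains. They deduced global $C^{1,1-\eps}$ regularity for Dini densities, extending \cite{SY}, and $C^{2,\alpha}$ regularity for $C^{1,\alpha}$ convex domains. The first result was extended to continuous densities by Chen, Li and Wang; see \cite[\S1]{CFT}. Our set $\Omega_1$ need not be convex. However, if $\ell$ is a supporting function of $u_1$ at a point of $\F$, then $\Omega_1$ locally contains the convex set $\{u_2<\ell\}$, and this set fills all but a vanishing proportion of the section $\{u<\ell+h\}$. Consequently the formula of \cite{CT} survives with a small error, which gives Theorems \ref{t1} and \ref{t4}(i),(ii).

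\emph{A three-point maximum principle.} For a flat boundary and constant densities, a tangential $C^{1,1}$ bound follows from Caffarelli's version of Pogorelov's estimate \cite{C96}. Here the equation cannot be differentiated, and the curvature of the boundary is the very quantity to be bounded. We use a three-point function of the kind introduced by Korevaar \cite{K}. A three-point principle with a moving middle point was recently used by Hung, Liu and Trudinger \cite{HLT} for interior estimates, including for the Monge--Amp\`ere equation. To work at the free boundary we push the two outer points into $\Omega_1$, and we arrange that passing from one scale to the next costs only a factor $1+R^\sigma$. The product of these factors converges.

\emph{Obliqueness.} This is the main step of \cite{CL}. As in \cite{CT} for convex domains, it becomes short once the monotonicity formula is available. The $C^{2,\alpha}$ estimate then follows by the perturbation method of \cite{C96,JW,CLW1,CLW2}, and higher regularity by a transformation in the spirit of \cite{KNS}.

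Section \ref{S2} localises the problem. Sections \ref{S3} and \ref{S4} prove the $C^{1,1-\eps}$ and $C^{1,1}$ regularity of $\F$. Section \ref{S5} contains the obliqueness and the higher order estimates, and Section \ref{S6} the example.

\section{Preliminaries}\label{S2}

Throughout, $\Omega^*=\bigcup_{i=1}^m\Omega_i^*$, where either $m=2$ or the closures are pairwise disjoint. The constants $c,C$ may depend on the data, on a fixed point $\bar x\in\F$ and on $\eps$, but not on the scale or on a variable base point near $\bar x$. We write $a\approx b$ if $cb\le a\le Cb$.

The sets $\sd v(y)$ and $\sd u_i(x)$ are the sets of maximisers in \eqref{defs}. For $x\in\Omega$, the relations $y\in\sd u(x)$, $x\in\sd v(y)$ and $u(x)+v(y)=x\cdot y$ are equivalent. Hence \eqref{push} gives
\begin{equation}\label{mass}
\int_{\sd v(E)}f=\int_Eg\qquad\text{for every Borel set }E .
\end{equation}
Since $Du\in\Omega^*$ a.e.\ in $\Omega$, the extreme points of $\sd u(x)$, $x\in\Omega$, lie in $\ol{\Omega^*}$. Moreover $u_i(x)=u(x)$ exactly when $\sd u(x)$ meets $\ol{\Omega_i^*}$, and then $\sd u_i(x)=\sd u(x)\cap\ol{\Omega_i^*}$.

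Let $Z$ be a bounded open convex set with centre of mass $q$, and let $Z':=\frac12(q+Z)$. Recall that $q+z\in Z$ implies $q-z/n\in Z$. If $\ell$ is affine and $v-\ell$ has oscillation at most $h$ on $Z$, then John's lemma and \eqref{mass} give
\begin{equation}\label{alex}
|Z'\cap\Omega^*|\le\lambda^2|\sd v(Z')|\le Ch^n/|Z| .
\end{equation}
The graph of $v$ contains no line. So for all $q\in\R^n$ and $h>0$ there is an affine function $\ell$ with $\ell(q)=v(q)+h$ such that the \emph{centred section} $S^c_h(q):=\{v<\ell\}$ is bounded and has centre of mass $q$; see \cite{C92b} or \cite[Appendix A]{CM}. By concavity, $\ell-v\le(n+1)h$ in $S_h^c(q)$.

The next lemma is a form of Caffarelli's doubling argument \cite{C92b}. It uses a device of Figalli and Kim \cite{FK} for non-convex $\Omega$, and is close to the argument of \cite[Section 3]{CL}.

\begin{lemma}\label{leng}
Let $\bar x\in\Omega$, let $\bar y$ be an extreme point of $\sd u(\bar x)$, and let $r_0>0$. There are $r_1\in(0,r_0)$ and $\eta,C>0$ with the following property. Suppose that $y_0,y_1\in B_{r_1}(\bar y)$, that $\sd v(y_1)$ meets $B_{r_1}(\bar x)$, and that
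\begin{equation}\label{star}
\tfrac12(q+y)\in\Omega^*\qquad\text{for all }q\in[y_0,y_1],\ y\in\Omega^*\cap B_{r_0}(\bar y).
\end{equation}
Then for every supporting affine function $\ell_0$ of $v$, the function $\tilde v:=v-\ell_0$ satisfies
\begin{equation}\label{eng}
\tilde v\big(y_1+\eta(y_1-y_0)\big)\le C\max\{\tilde v(y_0),\tilde v(y_1)\}.
\end{equation}
\end{lemma}

\begin{proof}
There are $r_1,h_1>0$ such that $S_h^c(q)\subset B_{r_0}(\bar y)$ for $q\in B_{r_1}(\bar y)$ and $h\le h_1$. Otherwise we find $q_k\to\bar y$, $h_k\to0$ and $|z_k|=r_0/(2n)$ with $q_k\pm z_k\in S^c_{h_k}(q_k)$. Then $v(q_k+z_k)+v(q_k-z_k)\le2v(q_k)+2h_k$. In the limit $\bar y\pm z\in\sd u(\bar x)$ for some $z\neq0$, contradicting extremality. We also take $B_{2r_1}(\bar x)\subset\Omega$.

Let $D$ be the maximum in \eqref{eng}. As $v$ is Lipschitz, we may assume $D<h_1/2$. Fix $h\in(2D,h_1]$ and set
\[
y_t=y_0+t(y_1-y_0),\quad\theta=\tfrac1{2n+1},\quad q=y_{1-\theta},\quad Z=S_h^c(q)=\{v<\ell\}.
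\]
The function $l(t)=(\ell-\ell_0)(y_t)$ is affine, $k(t)=(\ell-v)(y_t)$ is concave, $k(1-\theta)=h$, and $0\le l-k\le D$ on $[0,1]$.

We claim that $k(1)>h/2$. If not, $l(1)<h\le l(1-\theta)$, so $l(0)>h$ and $y_0\in Z$. Hence $y_{1+\theta}=q-(y_0-q)/n\in Z$. But concavity gives $k(1+\theta)\le2k(1)-h\le0$. This proves the claim.

Consider the convex set
\[
P:=\{p: v(y_1)+p\cdot(z-y_1)\le\ell(z)\ \ \forall\, z\in Z\}=D\ell+k(1)(Z-y_1)^\circ ,
\]
where $^\circ$ denotes the polar body. For $p\in P$ the minimum of $v(z)-p\cdot z$ over $\ol Z$ is attained in $Z$. Thus $\sd v(y_1)\subset P\subset\sd v(Z)\subset\ol\B$. Contracting $P$ towards a point of $P\cap B_{r_1}(\bar x)$, we see that $|P|\le C|P\cap\Omega|$. By \eqref{mass}, \eqref{star} and \eqref{alex},
\[
|P|\le C|Z\cap\Omega^*|\le C|Z'\cap\Omega^*|\le Ch^n/|Z| .
\]
So $|Z|\,|(Z-y_1)^\circ|\le C$. In coordinates in which $Z$ is normalised, $(Z-y_1)^\circ$ contains a ball $B_c(0)$ and a vector of length $1/\dist(y_1,\partial Z)$. This distance is therefore bounded below, and $y_{1+\eta}\in Z$ for a uniform $\eta\in(0,\theta]$. Finally,
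\[
\tilde v(y_{1+\eta})<l(1+\eta)\le2l(1)\le2(n+1)h+2D ,
\]
and we let $h\downarrow2D$.
\end{proof}

\begin{lemma}\label{lext}
Let $\bar x\in\F$. Every extreme point $\bar y$ of $\sd u(\bar x)$ lies in exactly one $\ol{\Omega_i^*}$, and $\sd u(\bar x)\cap\ol{\Omega_i^*}=\{\bar y\}$. In particular, $\sd u(\bar x)$ is a polytope with at most $m$ vertices.
\end{lemma}

\begin{proof}
Let $I(y)=\{i:y\in\ol{\Omega_i^*}\}$. We claim that if $\bar y$ is extreme, $y\in\sd u(\bar x)$ and $I(\bar y)\subset I(y)$, then $y=\bar y$. Otherwise take $y_1=\bar y$ and $y_0\in[y,\bar y)$ close to $\bar y$. Condition \eqref{star} holds for small $r_0$. Applying \eqref{eng} with $D\ell_0=\bar x$ gives $\bar y+\eta(\bar y-y_0)\in\sd u(\bar x)$, which is impossible.

It remains to exclude $I(\bar y)=\{1,2\}$ when $m=2$. In that case any other extreme point $\bar y'$ satisfies $I(\bar y')\subset I(\bar y)$, contrary to the claim applied to $\bar y'$.
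\end{proof}

Now fix $\bar x\in\F$ and a vertex $\bar y$ of $\sd u(\bar x)$, say $\bar y\in\ol{\Omega_1^*}$. Put $\hat u:=\max_{j\ne1}u_j$.

\begin{lemma}[Localisation]\label{lloc}
There are $r>0$ and a ball $B\Subset\Omega$ centred at $\bar x$ such that the following hold, with $V:=\Omega^*\cap B_r(\bar y)=\Omega_1^*\cap B_r(\bar y)$.
\begin{itemize}
\item[(a)] The function $v$ is differentiable at each point of $\ol V$, $Dv(\ol V)\subset\Omega$, and \eqref{eng} holds for all $y_0,y_1\in\ol V$.
\item[(b)] After a rotation, $(y-\hat y)\cdot e_n\ge c_0>0$ for all $y\in\sd u_1(B)$ and $\hat y\in\sd\hat u(B)$. In $B$, the set $\Omega_1$ is the region above the Lipschitz graph $\{u_1=\hat u\}$.
\item[(c)] The function $u_1$ is differentiable at each point of $\ol{\Omega_1}\cap B$. Its gradient is a homeomorphism, with inverse $Dv$, from this set onto a relatively open subset of $\ol{\Omega_1^*}\cap B_r(\bar y)$. It maps $\Omega_1\cap B$ into $\Omega_1^*$ and $\partial\Omega_1\cap B$ into $\partial\Omega_1^*$.
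\end{itemize}
\end{lemma}

\begin{proof}
(a) Choose $r_0$ so that $B_{r_0}(\bar y)$ meets no $\Omega_j^*$ with $j\ne1$. Then \eqref{star} holds for $y_0,y_1\in\ol{\Omega_1^*}$. Let $y_1\in\ol{\Omega_1^*}$ be as in Lemma \ref{leng}, and let $\xi\in y_1-\Omega_1^*$. Take the supporting function $\ell_0$ at $y_1$ whose slope minimises $x\cdot\xi$ over $\sd v(y_1)$. Then $\tilde v(y_1-s\xi)=o(s)$ as $s\downarrow0$, and \eqref{eng} gives $\tilde v(y_1+\eta s\xi)=o(s)$. So $x\cdot\xi$ is constant on $\sd v(y_1)$ for an open set of $\xi$, and $v$ is differentiable at $y_1$. This applies first to $y_1=\bar y$. By upper semicontinuity of $\sd v$ it then applies to all $y_1\in\ol V$, if $r$ is small.

(b) By Lemma \ref{lext}, $u_1(\bar x)=\hat u(\bar x)$, $\sd u_1(\bar x)=\{\bar y\}$, and $\sd\hat u(\bar x)$ is a compact convex subset of $\sd u(\bar x)\setminus\{\bar y\}$. Separate it from $\bar y$ by a hyperplane and use upper semicontinuity. We also arrange that $\sd u_1(B)\subset B_r(\bar y)$.

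(c) Let $x\in\ol{\Omega_1}\cap B$. By (b), an extreme point of $\sd u(x)$ maximising $y\cdot e_n$ lies in $\sd u_1(x)$. So $\sd u_1(x)$ is a point by Lemma \ref{lext}, and $Dv(Du_1(x))=x$. Conversely, if $y\in\ol V$ and $x=Dv(y)\in B$, then $u_1(x)=u(x)$, so $x\in\ol{\Omega_1}$ and $y=Du_1(x)$. Both gradients are continuous on these sets. The last assertion follows from invariance of domain.
\end{proof}

By (c) and \eqref{mass}, $u_1$ is a strictly convex Alexandrov solution of
\begin{equation}\label{MA}
\det D^2u_1=\frac{f}{g(Du_1)}\qquad\text{in }\Omega_1\cap B .
\end{equation}
If $f,g$ are $C^\alpha$, Caffarelli's interior theory \cite{C90,C92} gives $u_1\in C^{2,\alpha}_{\rm loc}(\Omega_1\cap B)$.

\section{$C^{1,1-\eps}$ regularity of $\F$}\label{S3}

In this section $f$ and $g$ are continuous. We keep the notation of Lemma \ref{lloc}, and let $B'$ be the ball concentric with $B$ of half the radius. Take any base point $x_0\in\ol{\Omega_1}\cap\ol{B'}$. After translating both variables and subtracting the same affine function from $u$ and all $u_j$, we may assume
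\begin{equation}\label{norm}
x_0=0,\qquad Du_1(0)=0,\qquad u(0)=v(0)=0 .
\end{equation}
Then $u,u_1,v\ge0$. For $y\in\ol V$ put $\psi(y):=y\cdot Dv(y)=v(y)+u(Dv(y))$.

There is $C_0\geq1$ such that, for all $y,y'\in\ol V$,
\begin{equation}\label{pair}
\psi(y)\le C_0\min\{v(y),u(Dv(y))\},\qquad |y\cdot Dv(y')|\le C_0\max\{v(y),v(y')\}.
\end{equation}
Indeed, \eqref{eng} and convexity give $(y'-y)\cdot Dv(y')\le C\max\{v(y),v(y')\}$. Taking $y=0$ yields $\psi\le Cv$. The same argument with the roles of $0$ and $y$ exchanged, and $\ell_0$ the supporting function at $y$, yields $\psi\le Cu(Dv)$. The lower bound for $y\cdot Dv(y')$ follows since $\psi(y')\ge0$, and the upper bound since $y\cdot Dv(y')\le v(y)+\psi(y')$.

Define
\[
S_h:=\{x\in\B:u<h\},\qquad S_h^*:=\{y\in\Omega_1^*:v<h\},\qquad E_h:=\{y\in V:\psi<h\}.
\]
The zero sets of $u$ in $\ol\B$ and of $v$ in $\ol{\Omega_1^*}$ are $\sd v(0)=\{0\}$ and $\sd u_1(0)=\{0\}$. By compactness, the convex sets $S_h$ and $S_h^*$ shrink to the origin as $h\to0$, uniformly in the base point. Hence
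\[
\omega(h):=\sup_{x\in S_h\cap\Omega_1}\Big(|Du_1(x)|+|f(x)-f(0)|+|g(Du_1(x))-g(0)|\Big)
\]
tends to $0$ uniformly. We consider $h\le h_0$, where $h_0$ is so small that $S_h\Subset B$, $S_h^*\subset V$ and $\omega(h)$ is small. By \eqref{pair},
\begin{equation}\label{incl}
S^*_{h/C_0}\subset E_h\subset S_h^*,\qquad S_{h/C_0}\cap\Omega_1\subset Dv(E_h)\subset S_h\cap\Omega_1 .
\end{equation}
For $0<t\le1$ we have $tS_h\subset S_{th}$ and $tS_h^*\subset S^*_{th}$. Together with \eqref{alex} for $Z=S_h^*$, this gives
\begin{equation}\label{vol}
|E_{h/2}|\approx|E_h|\approx|S_h^*|\le Ch^{n/2}.
\end{equation}

\begin{lemma}[Almost convexity]\label{lconv}
The convex set $K:=\{x\in B:\hat u(x)<0\}$ satisfies $K\subset\Omega_1$, $0\in\ol K$ and
\[
|S_h\setminus K|\le C\omega(h)|S_h| .
\]
Consequently, for small $h_0$, we have $|S_h\cap\Omega_1|\ge\frac12|S_h|$ and $|S_h|\approx|E_h|$, and the set $E_h':=\{y\in E_h:Dv(y)\in K\}$ satisfies $|E_h\setminus E_h'|\le C\omega(h)|E_h|$.
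\end{lemma}

\begin{proof}
Since $u_1\ge0$, we have $K\subset\Omega_1$. By Lemma \ref{lloc}(b), $\partial_n\hat u\le-c_0$ in $B$. As $\hat u(0)\le0$, the points $te_n\in B$ with $t>0$ lie in $K$. Let $L>0$ satisfy $u(Le_n)=h$. Then $h\le L\omega(h)$.

Let $A$ be the $(n-1)$-dimensional measure of the projection of $S_h$ along $e_n$. Convexity gives $|S_h|\ge cLA$. On the other hand, $S_h\setminus K\subset\{0\le\hat u<h\}$ meets each vertical line in length at most $h/c_0$. Hence $|S_h\setminus K|\le ChA\le C\omega(h)|S_h|$. The other assertions follow from \eqref{incl} and \eqref{mass}.
\end{proof}

The maps $Du_1$ and $Dv$ are mutually inverse, preserve null sets, and are differentiable almost everywhere. So for a.e.\ $y\in E_{h_0}$, with $x=Dv(y)$, the matrices $D^2u_1(x)$ and $D^2v(y)$ are inverse to each other. By the Cauchy--Schwarz inequality, the quantities
\[
a:=x\cdot D^2u_1(x)x,\qquad b:=y\cdot D^2v(y)y
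\]
satisfy $ab\ge\psi^2$. If $v$ is homogeneous of degree two, then $b=\psi$. We measure the defect by
\[
\delta(h):=\frac1{h^2|E_h|}\int_{E_h}(\psi-b)_+^2\,dy .
\]
The following is a version, with an error term, of the monotonicity formula of \cite{CT}.

\begin{lemma}\label{lmono}
For $h\le h_0$,
\begin{equation}\label{mono}
\frac14\int_h^{h_0}\delta(s)\frac{ds}s\le\log\frac{|E_h|}{h^{n/2}}+C+C\int_h^{h_0}\omega(s)\frac{ds}s .
\end{equation}
\end{lemma}

\begin{proof}
Let $F(h)=\int_V(h-\psi)_+\,dy$. Then $F'(h)=|E_h|$ a.e., and $ch|E_h|\le F(h)\le h|E_h|$ by \eqref{vol}.

A ray from the origin which meets $V$ does so in an interval $0<s<R$. On it, $p:=\min\{\psi,h\}$ is continuous and nondecreasing, so
\[
\int_0^Rs^np'\,ds\le\int_0^Rs^n\,dp\le n\int_0^Rs^{n-1}(h-p)\,ds .
\]
Since $sp'=\psi+b$ a.e.\ in $E_h$, integration over the directions gives
\[
\int_{E_h}(\psi+b)\,dy\le nF(h).
\]
Apply the same argument to $x\cdot Du_1(x)$ on the convex set $K$, and change variables using $f\,dx=g\,dy$. This gives
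\[
\int_{E_h'}(\psi+a)\,dy\le(n+C\omega(h))F(h).
\]
In $E_h$ we have $a+b-2\psi\ge(\psi-b)^2/b\ge(\psi-b)_+^2/h$. Adding the two inequalities,
\[
\int_{E_h'}\Big(4\psi+\frac{(\psi-b)_+^2}h\Big)dy\le(2n+C\omega(h))F(h).
\]
The integrand is at most $5h$, so by Lemma \ref{lconv} we may replace $E_h'$ by $E_h$ after increasing $C$. As $\int_{E_h}\psi=hF'-F$, we obtain
\[
\frac{hF'(h)}{F(h)}\le1+\frac n2-\frac{\delta(h)}4+C\omega(h).
\]
Now integrate against $dh/h$, noting that $F(h_0)\ge c$ because $\psi\le C|y|$.
\end{proof}

\begin{lemma}\label{lrad}
For every $\eps>0$, the inradius $\varrho(h)$ of $S_h^*$ satisfies $\varrho(h)\ge ch^{\frac12+\eps}$.
\end{lemma}

\begin{proof}
Let $h\le h_1:=h_0/C_0$. For a.e.\ $y\in S_h^*$, the function $\varphi(t)=v(ty)$ satisfies $(\varphi'/t)'\ge-t^{-3}(\psi-b)_+(ty)$ in the sense of distributions. Hence
\[
4v(y/2)-v(y)=\int_0^1s\Big(\frac{\varphi'(s/2)}{s/2}-\frac{\varphi'(s)}s\Big)ds\le\frac32\int_0^1(\psi-b)_+(ty)\frac{dt}t .
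\]
The average of $(\psi-b)_+(ty)$ over $y\in S_h^*$ is at most $C_0th$, since $\psi(ty)\le t\psi(y)$. It is also at most $Ct^{-n}h\,\delta(C_0h)^{1/2}$, since $tS_h^*\subset E_{C_0h}$. Therefore
\[
\frac1{|S_h^*|}\int_{S_h^*}\big(4v(y/2)-h\big)_+dy\le Ch\,\delta(C_0h)^{\frac1{2n+2}} .
\]

Fix a small $\sigma>0$, and call $h$ \emph{good} if $\delta(C_0h)\le\delta_\sigma$. If $\delta_\sigma$ is small and $h$ is good, the convex set $G=\{y\in S_h^*:4v(y/2)<(1+\sigma)h\}$ fills as large a proportion of $S_h^*$ as we wish. It then contains the $(1-\sigma)$-dilate of $S_h^*$ about its centre of mass, because a half-space containing a point of this dilate contains a proportion $c\sigma^n$ of $S_h^*$. Since $\frac1{2(1+\sigma)}G\subset S^*_{h/4}$, we get
\[
\varrho(h/4)\ge\frac{1-\sigma}{2(1+\sigma)}\varrho(h)\ \text{ for good }h,\qquad\varrho(h/4)\ge\frac14\varrho(h)\ \text{ for all }h .
\]

By \eqref{vol} and \eqref{mono}, $\int_{4^{-N}h_0}^{h_0}\delta(s)\,ds/s=o(N)$, uniformly in the base point. So for each $N$ there is $h_*\in[h_1/4,h_1]$ such that all but $o(N)$ of the heights $4^{-k}h_*$, $0\le k<N$, are good. Hence
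\[
\varrho(4^{-N}h_1)\ge c\,4^{-o(N)}\Big(\frac{1-\sigma}{2(1+\sigma)}\Big)^N .
\]
The lemma follows on taking $\sigma$ small.
\end{proof}

\begin{proposition}\label{pgrow}
For every $\eps\in(0,1)$, under the normalisation \eqref{norm} and for all $x\in\B$,
\begin{gather}
0\le u_1(x)\le C|x|^{2-\eps},\qquad|y|\le C|x|^{1-\eps}\ \text{ for }y\in\sd u_1(x),\label{up}\\
u(x)\ge c|x|^{2+\eps}.\label{low}
\end{gather}
The constants are independent of $x_0\in\ol{\Omega_1}\cap\ol{B'}$.
\end{proposition}

\begin{proof}
By \eqref{vol} and Lemma \ref{lrad}, $\diam S_h^*\le C|S_h^*|\varrho(h)^{1-n}\le Ch^{\frac12-(n-1)\eps}$. As $\eps$ is arbitrary, $v\ge c|y|^{2+\eps}$ in $\Omega_1^*$ for every $\eps$. Now \eqref{up} follows from \eqref{defs} and convexity.

If $x\in S_h\cap\Omega_1$, then \eqref{pair} gives $|x\cdot y|\le Ch$ for all $y\in S_h^*$. So $|x|\le Ch/\varrho(h)\le Ch^{\frac12-\eps}$. Such points make up at least half of the convex set $S_h$. Hence $\diam S_h\le Ch^{\frac12-\eps}$ for every $\eps$, which gives \eqref{low}.
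\end{proof}

\begin{proof}[Proof of Theorem \ref{t1} and of Theorem \ref{t4}(i),(ii)]
Let $\bar x=0\in\F$ and $u(0)=0$, so that $v\ge0$ and $\Sigma:=\sd u(0)=\{v=0\}$. By Lemma \ref{lext}, $\Sigma$ is a polytope with vertices $\bar y_i\in\ol{\Omega_i^*}$, $i\in I$.

Applying \eqref{low} at each vertex gives $v(\bar y_i+z)\le C|z|^{2-\eps}$ for $|z|\le1$. By convexity, $v(p+z)\le C|z|^{2-\eps}$ for all $p\in\Sigma$. Suppose that $p$ is not a vertex, so that $p\pm\xi\in\Sigma$ for some $\xi\ne0$. Every $x\in\sd v(B_t(p))$ then satisfies $|x|\le Ct^{1-\eps}$ and $|x\cdot\xi|\le Ct^{2-\eps}$. By \eqref{mass},
\[
|\Omega^*\cap B_t(p)|=O(t^{n+1-n\eps})=o(t^n)
\]
when $\eps<1/n$. A convex domain has positive density at every point of its closure, so $p\notin\ol{\Omega^*}$. This proves Theorem \ref{t4}(i), and shows that $u_j(0)<u(0)$ for $j\notin I$.

For $i\in I$, Lemma \ref{lloc} and \eqref{up} show that near $0$ the set $\Omega_i$ is Lipschitz and $u_i\in C^{1,1-\eps}(\ol{\Omega_i})$. Let $\tilde u_i$ be a $C^{1,1-\eps}$ Whitney extension of $u_i|_{\ol{\Omega_i}}$. The set $\T$ consists of the points where at least three $u_i$ equal $u$. So it is closed, and near $0$ it lies in the union of the sets $\{\tilde u_i=\tilde u_j=\tilde u_k\}$ with distinct $i,j,k\in I$. Three vertices of a polytope are never collinear, so these sets are submanifolds of codimension two.

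If $0\notin\T$, which is always the case for $m=2$, we may take $I=\{1,2\}$. Near $0$, the set $\F$ is then the Lipschitz graph $\{u_1=u_2\}$. For $x_0\in\F$ put
\begin{equation}\label{wi}
w_i(x):=u_i(x)-u_i(x_0)-Du_i(x_0)\cdot(x-x_0),\qquad\nu(x_0):=\frac{Du_1(x_0)-Du_2(x_0)}{|Du_1(x_0)-Du_2(x_0)|}.
\end{equation}
For $x\in\F$, the equality $u_1(x)=u_2(x)$ gives
\begin{equation}\label{flat}
|\nu(x_0)\cdot(x-x_0)|\le C|w_1(x)-w_2(x)| .
\end{equation}
By \eqref{up}, $\F$ is $C^{1,1-\eps}$, and $\nu$ is its unit normal pointing into $\Omega_1$.
\end{proof}

\section{$C^{1,1}$ regularity of $\F$}\label{S4}

From now on $f,g$ are $C^\alpha$, and we work near a point $\bar x\in\F\setminus\T$ at which $\Omega_1$ and $\Omega_2$ meet. Thus Theorem \ref{t4}(iii) is proved together with Theorem \ref{t2}.

Take $x_0\in\F$ near $\bar x$, normalise as in \eqref{norm}, write $w=u_1$, and rotate so that $\nu(0)=e_n$. Fix
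\[
\kappa=\alpha/16,\qquad\eps=\kappa/10 .
\]
Near the origin $\Omega_1=\{x_n>\rho(x')\}$ with $|\rho(x')|\le C|x'|^{2-\eps}$. By \eqref{MA} and \eqref{up},
\begin{equation}\label{osc}
\operatorname*{osc}_{\Omega_1\cap B_{2R}}\log\det D^2w\le CR^\kappa .
\end{equation}

Fix a unit vector $e\perp e_n$. For $x\in\ol{\Omega_1}$ near $0$ and small $a,b>0$, consider the second divided difference
\[
Q(x,a,b):=\frac1{a+b}\Big(\frac{w(x+ae)-w(x)}a+\frac{w(x-be)-w(x)}b\Big).
\]
Estimate \eqref{up} at the base point $x$ gives
\begin{equation}\label{Qrough}
0\le Q(x,a,b)\le C(a+b)^{-\eps}.
\end{equation}
We shall bound, independently of $R$, the quantity
\[
M(R):=\max\Big\{1,\ \sup\big\{Q(x,a,b):x\in\ol{\Omega_1}\cap\ol{B_R},\ a+b=R^{1+\kappa}\big\}\Big\}.
\]

\begin{lemma}\label{l3pt}
Let $R$ be small, and put $\gamma=R^{\kappa/4}$, $\Lambda=R^{-2-\kappa/2}$ and $\mu=R^{5/2}$. If $x\in\ol{\Omega_1}\cap\ol{B_R}$ and $a+b\le R^{1+\kappa}$, then
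\[
Q(x,a,b)\le M(R)(ab)^{-\gamma}+\Lambda w(x)+\frac{2\mu}{ab}.
\]
\end{lemma}

\begin{proof}
For such $(x,a,b)$ write $q=ab$, $t=b/(a+b)$, $\phi(q)=M(R)q^{1-\gamma}$ and
\[
x_+=x+ae+R^{7/4}e_n,\qquad x_-=x-be+R^{7/4}e_n .
\]
Since $R^{7/4}\gg R^{2-\eps}$, both $x_\pm$ lie in $\Omega_1\cap B_{2R}$. Define
\[
\Phi(x,a,b):=tw(x_+)+(1-t)w(x_-)-w(x)-\phi(q)-\Lambda qw(x).
\]
By \eqref{up}, the sum of the first three terms differs from $qQ$ by at most $CR^{7/4+1-\eps}\le\mu/2$. So it suffices to prove $\Phi<\mu$. Suppose that this fails.

\emph{Step 1. Location of the maximum.} Wherever $\Phi\ge\mu$, we have
\begin{equation}\label{touch}
qQ\ge\phi(q)+\Lambda qw(x)+\mu/2 .
\end{equation}
As $Q\le Cq^{-\eps/2}$ by \eqref{Qrough}, this forces $q\ge R^3$. Hence $a,b\ge R^2$ and $Q\le CR^{-2\eps}$. Thus $\{\Phi\ge\mu\}$ is compact, and $\Phi$ attains its maximum at some $(x,a,b)$.

There \eqref{touch} gives $Q>M(R)$, so $a+b<R^{1+\kappa}$. By \eqref{low} it also gives
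\[
c|x|^{2+\eps}\le w(x)\le Q/\Lambda\le CR^{2+3\eps},
\]
so $|x|<R$. Finally, put $\theta:=\Lambda q$ and $N:=\phi'(q)+\Lambda w(x)$. Then
\begin{equation}\label{thN}
\theta\le R^\kappa,\qquad\tfrac12\le\phi'(q)\le N\le Q\le CR^{-2\eps}.
\end{equation}

\emph{Step 2. The point $x$ is not on $\F$.} Otherwise $D_x\Phi=-s\nu(x)$ for some $s\ge0$, that is,
\[
y^*:=\frac{tDw(x_+)+(1-t)Dw(x_-)}{1+\theta}=Dw(x)-\frac s{1+\theta}\,\nu(x).
\]
Since $Dw(x_\pm)\in\Omega_1^*$ and $0\in\ol{\Omega_1^*}$, convexity gives $y^*\in\Omega_1^*$. As $Dw(x)\in\partial\Omega_1^*$, we have $s>0$. By \eqref{wi}, the segment from $Du_1(x)$ to $Du_2(x)$ then enters $\Omega_1^*$. This segment lies in $\sd u(x)$, so we have contradicted Lemma \ref{lext}.

\emph{Step 3. Second order conditions.} Now $x\in\Omega_1$, and $\Phi$ is $C^2$ near its maximum point. Let $A=D^2w(x)$ and $A_\pm=D^2w(x_\pm)$. By the symmetry $(e,a,b)\to(-e,b,a)$ we may assume $t\ge\frac12$.

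First translate the three points together. This gives $tA_++(1-t)A_-\le(1+\theta)A$. Let $X_\pm=A^{-1/2}A_\pm A^{-1/2}$. For a positive matrix $X$ with eigenvalues $\xi_j$, put
\[
H(X):=\tr X-n-\log\det X=\sum_j(\xi_j-1-\log\xi_j)\ge0 .
\]
By \eqref{osc} and \eqref{thN}, $tH(X_+)+(1-t)H(X_-)\le CR^\kappa$. Since $t\ge\frac12$, the eigenvalues of $X_+$ are within $CR^{\kappa/2}$ of $1$. In particular,
\begin{equation}\label{v1}
w_{ee}(x_+)\ge(1-CR^{\kappa/2})\,w_{ee}(x).
\end{equation}

Next move only the middle point, along $s\mapsto(x+se,a-s,b+s)$. The points $x_\pm$ stay fixed, $t$ is affine in $s$, and $q$ becomes $q+(a-b)s-s^2$. Hence
\[
-(1+\theta)w_{ee}(x)-\phi''(q)(a-b)^2+2N-2\Lambda(a-b)w_e(x)\le0 .
\]
We have $\phi''<0$, and $\Lambda(a+b)|Dw(x)|\le CR^{\kappa/2-\eps}$ by \eqref{up}. Therefore
\begin{equation}\label{v2}
(1+\theta)w_{ee}(x)\ge2N-CR^{\kappa/2-\eps}.
\end{equation}

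Finally vary only $a$. The nonpositive function $(a+b)(\Phi-\max\Phi)$ vanishes at our point. Up to terms affine in $a$, it equals $bw(x_+)-(a+b)\big(\phi(ab)+\Lambda ab\,w(x)\big)$. Differentiating twice in $a$ and using $q\phi''=-\gamma\phi'$, we find
\begin{equation}\label{v3}
w_{ee}(x_+)\le2N+(a+b)b\,\phi''(q)\le2N+q\phi''(q)\le2N-\gamma/2 .
\end{equation}

Combining \eqref{thN}--\eqref{v3} gives $R^{\kappa/4}=\gamma\le CR^{\kappa/2-2\eps}=CR^{3\kappa/10}$. This is false for small $R$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{ptan} and Theorem \ref{t2}(i)]
We claim that, for all $R$ below some uniform $R_0$,
\begin{equation}\label{iter}
M(R^{1+\kappa})\le(1+R^{\kappa/6})M(R).
\end{equation}
Let $x\in\ol{\Omega_1}$, $|x|\le R^{1+\kappa}$ and $a+b=d:=R^{(1+\kappa)^2}$. Put $s=R^\kappa d$. By convexity, $(a+b)Q$ is nondecreasing in $a$ and in $b$, so
\[
Q(x,a,b)\le(1+2R^\kappa)\,Q(x,a+s,b+s).
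\]
We apply Lemma \ref{l3pt} to the right-hand side. Here $q=(a+s)(b+s)\ge sd=R^{2+5\kappa+2\kappa^2}$. Using \eqref{up} and $\kappa<1/16$, we obtain for small $R$
\[
q^{-\gamma}\le1+R^{\kappa/5},\qquad\Lambda w(x)\le R^\kappa,\qquad\mu/q\le R^\kappa .
\]
Since $M(R)\ge1$, this proves \eqref{iter}.

By \eqref{Qrough}, $M$ is bounded on $[R_0^{1+\kappa},R_0]$. The product $\prod_{j\ge0}\big(1+R_0^{(1+\kappa)^j\kappa/6}\big)$ converges, so $M$ is bounded on $(0,R_0]$, uniformly in $x_0$ and $e$. Taking $x=0$ and $a=b$ gives $w(ae)+w(-ae)\le Ca^2$. As $w\ge0$, and the same argument applies to $u_2$, Proposition \ref{ptan} follows.

For $x=(x',\rho(x'))\in\F$, Proposition \ref{ptan} and \eqref{up} give
\[
0\le w_i(x)\le w_i(x',0)+C|x|^{1-\eps}|\rho(x')|\le C|x|^2 .
\]
By \eqref{flat}, $|\nu(x_0)\cdot(x-x_0)|\le C|x-x_0|^2$ for all $x,x_0\in\F$ near $\bar x$. Hence $\F$ is $C^{1,1}$.
\end{proof}

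\section{Obliqueness and higher order estimates}\label{S5}

\subsection{Obliqueness}
No smoothness of the target is needed here.

\begin{lemma}\label{lobl}
If $x_0\in\F\setminus\T$ and $\nu^*$ is a unit inner normal of $\Omega_1^*$ at $Du_1(x_0)$, then $\nu(x_0)\cdot\nu^*>0$.
\end{lemma}

\begin{proof}
Normalise as in \eqref{norm}, take $\eps=1/4$, and suppose that $\nu\cdot\nu^*\le0$. Since $\F$ is $C^{1,1-\eps}$, the point $x=-t\nu^*+Ct^{2-\eps}\nu$ lies in $\Omega_1$ for a suitable $C$ and all small $t>0$. We have $\nu^*\cdot Du_1(x)\ge0$, so \eqref{up} and \eqref{low} give
\[
ct^{2+\eps}\le u_1(x)\le x\cdot Du_1(x)\le Ct^{2-\eps}|Du_1(x)|\le Ct^{3-2\eps}.
\]
This is false for small $t$.
\end{proof}

\subsection{$C^{2,\alpha}$ estimates}
The next result involves the boundary of only one target.

\begin{proposition}\label{pC2}
If $\Omega_1^*$ is $C^{1,\alpha}$, then $u_1|_{\Omega_1}$ is $C^{2,\alpha}$ up to $\F$ near $\bar x$.
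\end{proposition}

Let $x_0\in\F$ be near $\bar x$, and let $w=w_1$ be as in \eqref{wi}. Choose linear coordinates centred at $x_0$ in which $e_1,\dots,e_{n-1}$ form an orthonormal basis of the tangent plane of $\F$, and $e_n=\nu^*$. By Lemma \ref{lobl} and continuity, this change of variables and its inverse are uniformly bounded. After multiplying $w$ by a constant, we have near $0$
\begin{equation}\label{setup}
\begin{gathered}
\Omega_1=\{x_n>\rho(x')\},\qquad|\rho(x')|\le C|x'|^2,\\
|\det D^2w-1|\le C(|x|+|Dw|)^\alpha\ \text{ in }\Omega_1,\qquad\partial_nw\le C|Dw|^{1+\alpha}\ \text{ on }\F .
\end{gathered}
\end{equation}
Moreover $w$ is nondecreasing in $x_n$ on $\R^n$, because $\Omega_1^*$ is convex. So $W(x):=w(x',|x_n|)$ is convex, and $0\le w\le W$. For every small $\tau>0$,
\begin{equation}\label{tau}
c|x|^{2+\tau}\le W(x)\le C|x|^{2-\tau}\qquad\text{near }0 .
\end{equation}
This follows from Proposition \ref{pgrow}; for the lower bound, compare $x$, where $x_n\geq0$, with $x+C|x|^2e_n\in\ol{\Omega_1}$.

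Let $D_h=\{W<h\}$, and let $z_h$ be the convex solution of $\det D^2z_h=1$ in $D_h$ with $z_h=h$ on $\partial D_h$. It is even in $x_n$ and smooth in $D_h$.

\begin{lemma}\label{lcomp}
If \eqref{tau} holds for some $\tau\in[0,\alpha/8]$, then $|W-z_h|\le Ch^{1+\frac\alpha2-2\tau}$ in $D_h$ for small $h$.
\end{lemma}

\begin{proof}
We have $D_h\subset B_R$ with $R=Ch^{1/(2+\tau)}$. Hence $0\le h-z_h\le R^2$. By convexity, $w$ has Lipschitz constant $CR^{1-\tau}$ in $B_{2R}$.

Let $D_h^+=D_h\cap\{x_n>0\}$ and $\tilde w(x)=w(x+C_1R^2e_n)$, with $C_1$ so large that the shift moves $\ol{D_h^+}$ into $\Omega_1$. With $\sigma=CR^{\alpha-2\tau}$, we get from \eqref{setup}
\[
|\tilde w-W|\le\sigma R^2,\quad|\det D^2\tilde w-1|\le\sigma\ \text{ in }D_h^+,\qquad0\le\partial_n\tilde w\le\sigma R\ \text{ on }D_h\cap\{x_n=0\}.
\]
For the last bound we also used \eqref{up} at the base point $(x',\rho(x'))$ with $\eps=(1-\alpha)/2$. It shows that $D\tilde w(x',0)$ differs from $Dw(x',\rho(x'))$ by at most $CR^{1+\alpha}$.

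Consider on $\ol{D_h^+}$ the functions
\[
\Psi_\pm:=\tilde w-h-(1\mp2\sigma)(z_h-h)\pm2\sigma Rx_n .
\]
Comparing determinants, $\Psi_+$ has no interior maximum and $\Psi_-$ has no interior minimum. On $D_h\cap\{x_n=0\}$ we have $\partial_nz_h=0$, so $\pm\partial_n\Psi_\pm>0$. Thus both extrema are attained on $\partial D_h$, where $|\Psi_\pm|\le3\sigma R^2$. It follows that $|W-z_h|\le C\sigma R^2\le Ch^{1+\frac\alpha2-2\tau}$.
\end{proof}

The following iteration is standard; compare \cite{C90,JW}.

\begin{lemma}\label{lsum}
Let $0<\beta<1$. If $|W-z_h|\le Ch^{1+\beta/2}$ in $D_h$ for all small $h$, then there is a quadratic form $P$ with $\det D^2P=1$, $D^2P\approx I$ and $|W-P|\le C|x|^{2+\beta}$ near $0$.
\end{lemma}

\begin{proof}
Let $h_k=4^{-k}h_0$ with $h_0$ small and fixed, and write $z_k=z_{h_k}$, $r_k=h_k^{1/2}$. Normalise $D_{h_k}$ by a linear map $T_k$ and divide all functions by $h_k$. Then $z_k$ has boundary value $1$, while its minimum and $z_k(0)$ are $O(r_k^\beta)$. So its constant Hessian determinant is comparable to $1$. By Alexandrov's estimate, $0$ is at distance at least $c$ from the boundary.

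Since $\frac14D_{h_k}\subset D_{h_{k+1}}\subset D_{h_k}$, the interior estimates of Pogorelov and of higher order (see \cite{F}) apply to both $z_k$ and $z_{k+1}$. On a fixed ball about $0$ they are uniformly convex and bounded in $C^5$. Their difference is $O(r_k^\beta)$ and solves a homogeneous linear uniformly elliptic equation. So it is $O(r_k^\beta)$ in $C^3$ on a smaller ball. In particular,
\[
(1-Cr_k^\beta)D^2z_k(0)\le D^2z_{k+1}(0)\le(1+Cr_k^\beta)D^2z_k(0).
\]
This inequality is invariant under linear maps. Hence, before normalisation, $D^2z_k(0)\approx I$ for all $k$, and so $r_kT_k$ and its inverse are bounded. Scaling back,
\[
|D^j(z_k-z_{k+1})|\le Cr_k^{2+\beta-j}\quad\text{in }B_{cr_k},\qquad0\le j\le3 .
\]
Summation shows that $|D^3z_k|\le Cr_k^{\beta-1}$ in $B_{cr_k}$. It also shows that the second order Taylor polynomials of $z_k$ at $0$ converge to a polynomial $P$, with $|z_k-P|\le Cr_k^{2+\beta}$ in $B_{cr_k}$. Hence $|W-P|\le C|x|^{2+\beta}$. Since $W\ge0=W(0)$, $P$ is a quadratic form.
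\end{proof}

\begin{proof}[Proof of Proposition \ref{pC2}]
The two lemmas with $\tau=\alpha/8$ and $\beta=\alpha/2$ show that \eqref{tau} holds with $\tau=0$. Applying them again, with $\tau=0$ and $\beta=\alpha$, gives $|W-P|\le C|x|^{2+\alpha}$. Also $|w-W|\le C|x|^3$ in $\Omega_1$.

Return to the original coordinates and put $J=f/g(Du_1)$. For each $x_0\in\F$ near $\bar x$ we have found a quadratic polynomial $P_{x_0}$ with $D^2P_{x_0}\approx I$, $\det D^2P_{x_0}=J(x_0)$, and
\[
|u_1-P_{x_0}|\le C|x-x_0|^{2+\alpha},\qquad|J-J(x_0)|\le C|x-x_0|^\alpha\qquad\text{in }\Omega_1\text{ near }x_0 .
\]
Comparing two such polynomials on a nearby ball in $\Omega_1$ of radius $c|x_0-x_0'|$ gives
\begin{equation}\label{PP}
|D^2P_{x_0}-D^2P_{x_0'}|\le C|x_0-x_0'|^\alpha .
\end{equation}
Let $x\in\Omega_1$ be at small distance $d$ from $\F$, attained at $x_0$. In $B_d(x)$, the function $u_1$ is within $Cd^{2+\alpha}$ of $P_{x_0}$. Caffarelli's interior estimates, rescaled, give $D^2u_1\approx I$ and $[D^2u_1]_\alpha\le Cd^{-\alpha}$ in $B_{d/2}(x)$. In particular $[J]_\alpha\le C$ there. The Schauder estimate for the linear equation satisfied by $u_1-P_{x_0}$, whose right-hand side is $J-J(x_0)$, now yields
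\[
|D^2u_1-D^2P_{x_0}|\le Cd^\alpha,\qquad[D^2u_1]_\alpha\le C\qquad\text{in }B_{d/4}(x).
\]
Together with \eqref{PP}, this proves the proposition.
\end{proof}

\subsection{Higher regularity}
We use the classical regularity theorem for elliptic systems (\cite{ADN}, \cite[Sections 6.7--6.8]{M}) in the following form. Let $U$ be a solution, $C^{2,\alpha}$ up to a flat boundary, of a nonlinear second order system with first order boundary conditions. Suppose that the linearisation at $U$ is elliptic and satisfies the complementing condition. If $k\ge1$, the equations are $C^{k,\alpha}$ and the boundary conditions are $C^{k+1,\alpha}$ in their arguments, then $U$ is $C^{k+2,\alpha}$ up to the boundary. If they are analytic, so is $U$.

\begin{proof}[Proof of Theorem \ref{t2}(ii),(iii)]
By Proposition \ref{pC2}, each $u_i|_{\Omega_i}$ has a $C^{2,\alpha}$ extension across $\F$. The implicit function theorem then gives the case $k=0$.

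Let $k\ge1$, $0\in\F$, $\bar y_i=Du_i(0)$ and $\bar y_1-\bar y_2=Le_n$ with $L>0$. Define $w_i$ by \eqref{wi} using these extensions. Since $Dw_i(0)=0$, the equation
\[
L\zeta(z)=w_2(z',\zeta(z)-z_n)-w_1(z',\zeta(z)+z_n)
\]
defines a $C^{2,\alpha}$ function $\zeta$ near $0$ with $\zeta(0)=0$ and $D\zeta(0)=0$. The graph of $\zeta(\cdot,0)$ is $\F$. So the maps
\[
X_1(z)=(z',\zeta(z)+z_n),\qquad X_2(z)=(z',\zeta(z)-z_n)
\]
are local diffeomorphisms taking $\{z_n>0\}$ to $\Omega_1$ and $\Omega_2$, respectively.

Put $U_i=w_i\circ X_i$. Then $\zeta=(U_2-U_1)/L$. Thus $X_i$, $DX_i$ and $p_i:=Dw_i(X_i)=(DX_i^{\,t})^{-1}DU_i$ are analytic functions of $(z,U,DU)$. Let $H_i$ be a local defining function of $\Omega_i^*$. By the chain rule and \eqref{MA}, $U=(U_1,U_2)$ solves
\begin{align*}
\det\big(D^2U_i-(p_i\cdot e_n)D^2\zeta\big)&=(\det DX_i)^2\,\frac{f(X_i)}{g(\bar y_i+p_i)}&&\text{in }\{z_n>0\},\\
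H_i(\bar y_i+p_i)&=0&&\text{on }\{z_n=0\}.
\end{align*}
At the origin $DU_i=p_i=0$. Therefore the principal part of the linearised problem at $0$ splits into two scalar elliptic equations. Each has its own first order boundary condition, which is oblique by Lemma \ref{lobl}. So the system is elliptic and satisfies the complementing condition near $0$. Hence $U$ is $C^{k+2,\alpha}$, or analytic in case (iii), and so are $\zeta$, $X_i$ and $w_i=U_i\circ X_i^{-1}$.
\end{proof}

\section{A singular set which is nowhere $C^2$}\label{S6}

\begin{proof}[Proof of Theorem \ref{t3}]
Let $\chi$ be an even, convex, Lipschitz, $C^1$ function on $\R$ with $\chi(t)=|t|\,\big(\log\frac1{|t|}\big)^{-1/2}$ near $0$. Let $\{t_j\}_{j\geq1}$ be dense in $\R$ with $|t_j|\le j$, and put
\[
G(y)=|y|^2+\sum_{j\ge1}2^{-j}\chi(y_1-t_j),\qquad\Omega_1^*=\{y\in\R^2:G(y)<G(0)+1\}.
\]
This domain is bounded, $C^1$ and strictly convex. Let $\Omega$ and $\Omega_2^*$ be discs with $\ol{\Omega_1^*}\cap\ol{\Omega_2^*}=\emptyset$, and let $f,g$ be constant. Since $\Omega$ is connected, $\F\ne\emptyset$.

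Call $\bar y\in\partial\Omega_1^*$ \emph{special} if $\bar y_2\ne0$ and $\bar y_1=t_j$ for some $j$. Such points are dense in $\partial\Omega_1^*$, so their preimages under $Du_1$ are dense in $\F$ by Lemma \ref{lloc}(c). At a special point, the convexity of $G-2^{-j}\chi(y_1-t_j)$ gives $\nu^*\cdot(y-\bar y)\ge c\chi(y_1-t_j)$ in $\Omega_1^*$. As $\nu^*$ is not parallel to $e_1$, it follows that
\begin{equation}\label{special}
\nu^*\cdot(y-\bar y)\ge c\,\chi(|y-\bar y|)\qquad\text{for }y\in\Omega_1^*\text{ near }\bar y .
\end{equation}
In the rest of the proof, constants may depend on $\bar y$.

\emph{Step 1. Growth in the normal direction.} Let $Du_1(x_0)$ be special, and use the coordinates introduced before \eqref{setup}. Near $0$ we have $\Omega_1=\{x_2>\rho(x_1)\}$ with $|\rho|\le Cx_1^2$. In $\Omega_1$ we have $\det D^2w=1$, and $\partial_2w\ge c\chi(\partial_1w)$ by \eqref{special}.

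For small $R$ put $\varrho=R^{5/4}$, $s=R^{3/2}$ and $\eta=CR^2$, so that $[-R,R]\times[\eta,2\varrho]\subset\Omega_1$. For $\eta\le t\le2\varrho$, Proposition \ref{pgrow} with $\eps=1/10$ gives
\[
\pm\partial_1w(\pm R,t)\ge\frac{w(\pm R,t)-w(0,t)}R\ge cR^{1+\eps}>\varrho .
\]
So the partial Legendre transform $w^\star(p,t)=\max_{|x_1|\le R}\{px_1-w(x_1,t)\}$ has an interior maximiser whenever $|p|\le\varrho$ and $\eta\le t\le2\varrho$. There it is harmonic, because $\det D^2w=1$. Hence $Y:=-\partial_tw^\star=\partial_2w$ is harmonic in $(p,t)$, and $Y\ge c\chi(p)\geq0$.

Consider the upper half-disc of radius $\varrho$ centred at $(0,\eta)$. Its Poisson kernel with pole $(0,\eta+s)$ is at least $cs/p^2$ at the points $(p,\eta)$ with $s\le p\le\varrho/2$. Therefore
\[
Y(0,\eta+s)\ge cs\int_s^{\varrho/2}\frac{\chi(p)}{p^2}\,dp\ge cs\sqrt{\log(1/s)} .
\]
The function $t\mapsto\min_{|x_1|\le R}w(x_1,t)$ is convex and nonnegative, with derivative $Y(0,t)$. Hence
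\begin{equation}\label{normal}
w(x_1,3s)\ge h:=cs^2\sqrt{\log(1/s)}\qquad\text{for }|x_1|\le R .
\end{equation}
Taking $x_1=0$ shows that $D^2u_1$ is unbounded near $x_0$, and so near every point of $\F$.

\emph{Step 2. No arc is $C^2$.} Suppose that an arc of $\F$ has a $C^2$ arclength parametrisation $x(\sigma)$. By Proposition \ref{pC2} applied to $\Omega_2^*$, the function $u\circ x=u_2\circ x$ is $C^2$. So
\[
k(\sigma):=(u\circ x)''(\sigma)-Du_1(x(\sigma))\cdot x''(\sigma)
\]
is continuous. For any base point $x(\sigma_0)$, the function $w_1$ of \eqref{wi} satisfies, by \eqref{up},
\[
(w_1\circ x)''(\sigma)=k(\sigma)+O(|\sigma-\sigma_0|^{1-\eps}).
\]
Since $w_1\circ x$ has a minimum at $\sigma_0$, we have $k\ge0$. If $k\equiv0$, then $w_1(x(\sigma))=O(|\sigma-\sigma_0|^{3-\eps})$, contrary to \eqref{low}. So $k>0$ on a subarc, and we choose $x_0$ in this subarc with $Du_1(x_0)$ special.

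In the coordinates of Step 1 we then have $w\ge cx_1^2$ on $\F$ near $0$. Since $w$ is nondecreasing in $x_2$, the same bound holds in $\Omega_1$ near $0$. With $h$ as in \eqref{normal}, it follows that
\[
S_h\cap\Omega_1\subset\{|x_1|\le C\sqrt h,\ -Ch\le x_2\le3s\}.
\]
As $s=o(\sqrt h)$, this gives $|S_h\cap\Omega_1|=o(h)$ as $R\to0$.

On the other hand, $\omega(h)\le Ch^{1/4}$ by Proposition \ref{pgrow}. So \eqref{mono} gives $|E_h|\ge ch$, and Lemma \ref{lconv} gives $|S_h\cap\Omega_1|\ge ch$. This contradiction completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ADN} S. Agmon, A. Douglis and L. Nirenberg, \emph{Estimates near the boundary for solutions of elliptic partial differential equations satisfying general boundary conditions II}, Comm. Pure Appl. Math. 17 (1964), 35--92.

\bibitem{Br} Y. Brenier, \emph{Polar factorization and monotone rearrangement of vector-valued functions}, Comm. Pure Appl. Math. 44 (1991), 375--417.

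\bibitem{C90} L. A. Caffarelli, \emph{Interior $W^{2,p}$ estimates for solutions of the Monge--Amp\`ere equation}, Ann. of Math. 131 (1990), 135--150.

\bibitem{C92} L. A. Caffarelli, \emph{The regularity of mappings with a convex potential}, J. Amer. Math. Soc. 5 (1992), 99--104.

\bibitem{C92b} L. A. Caffarelli, \emph{Boundary regularity of maps with convex potentials}, Comm. Pure Appl. Math. 45 (1992), 1141--1151.

\bibitem{C96} L. A. Caffarelli, \emph{Boundary regularity of maps with convex potentials II}, Ann. of Math. 144 (1996), 453--496.

\bibitem{CM} L. A. Caffarelli and R. J. McCann, \emph{Free boundaries in optimal transport and Monge--Amp\`ere obstacle problems}, Ann. of Math. 171 (2010), 673--730.

\bibitem{CLLLW} S. Chen, Q.-R. Li, Y. Li, J. Liu and X. Wu, \emph{Hausdorff dimension of the singular set in optimal transport}, arXiv:2610.28228.

\bibitem{CLL} S. Chen, Y. Li and J. Liu, \emph{Optimal (partial) transport to non-convex polygonal domains}, arXiv:2311.15655.

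\bibitem{CL} S. Chen and J. Liu, \emph{Regularity of singular set in optimal transportation}, arXiv:2210.13841.

\bibitem{CLW1} S. Chen, J. Liu and X.-J. Wang, \emph{Global regularity for the Monge--Amp\`ere equation with natural boundary condition}, Ann. of Math. 194 (2021), 745--793.

\bibitem{CLW2} S. Chen, J. Liu and X.-J. Wang, \emph{$C^{2,\alpha}$ regularity of free boundaries in optimal transportation}, Comm. Pure Appl. Math. (2023).

\bibitem{CFT} T. C. Collins, B. Firester and F. Tong, \emph{Optimal regularity of optimal transport and degenerations of convex cones}, arXiv:2609.37847.

\bibitem{CT} T. C. Collins and F. Tong, \emph{Boundary regularity of optimal transport maps on convex domains}, arXiv:2507.05395.

\bibitem{F} A. Figalli, \emph{The Monge--Amp\`ere equation and its applications}, European Mathematical Society, Z\"urich, 2017.

\bibitem{FK} A. Figalli and Y.-H. Kim, \emph{Partial regularity of Brenier solutions of the Monge--Amp\`ere equation}, Discrete Contin. Dyn. Syst. 28 (2010), 559--565.

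\bibitem{HLT} J.-Y. Hung, J. Liu and N. Trudinger, \emph{A new approach to interior estimates for fully nonlinear elliptic equations}, arXiv:2610.15457.

\bibitem{JW} H.-Y. Jian and X.-J. Wang, \emph{Continuity estimates for the Monge--Amp\`ere equation}, SIAM J. Math. Anal. 39 (2007), 608--626.

\bibitem{KNS} D. Kinderlehrer, L. Nirenberg and J. Spruck, \emph{Regularity in elliptic free boundary problems I}, J. Analyse Math. 34 (1978), 86--119.

\bibitem{KM} J. Kitagawa and R. J. McCann, \emph{Free discontinuities in optimal transport}, Arch. Ration. Mech. Anal. 232 (2019), 1505--1541.

\bibitem{K} N. J. Korevaar, \emph{Convex solutions to nonlinear elliptic and parabolic boundary value problems}, Indiana Univ. Math. J. 32 (1983), 603--614.

\bibitem{M} C. B. Morrey, \emph{Multiple integrals in the calculus of variations}, Springer, 1966.

\bibitem{SY} O. Savin and H. Yu, \emph{Regularity of optimal transport between planar convex domains}, Duke Math. J. 169 (2020), 1305--1327.

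\end{thebibliography}

\end{document}
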